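# Square complexes without periodic flats, and the undecidability of virtual specialness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite nonpositively curved square complex whose fundamental group is not hyperbolic and contains no $\mathbb Z^2$. Gromov's flat closing problem therefore has a negative answer for cube complexes, and in dimension two. The construction also shows that no algorithm decides whether a finite nonpositively curved square complex is virtually special, which answers a question of Bridson and Wilton. Hyperbolicity of such complexes is undecidable too. Finally, it is undecidable whether a strongly regular event structure is the unfolding of a finite 1-safe Petri net.

## 1. Introduction

### Previous results

**Flat closing.** Gromov [Gr] asked whether a group acting geometrically on a CAT(0) space that contains a flat plane must contain $\mathbb Z^2$. The answer is positive for Coxeter groups [CH] and for certain cube complexes [SW]. Martelli [Ma], following [IMM], recently gave a counterexample that arises from a 4-dimensional pseudo-Anosov homeomorphism. To my knowledge, none was known among cube complexes or in dimension two.

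Kari and Papasoglu [KP] built a nonpositively curved square complex from an aperiodic tile set, and Lukkarila [Lu] proved the tiling problem undecidable for tile sets of that kind. These results do not control all flats of the complex, because a flat may also use mirror images of the tiles.

**Virtual specialness.** Bridson and Wilton [BW] ask whether an algorithm can decide if a finite nonpositively curved cube complex is virtually special in the sense of [HW]. They prove a partial result: it is undecidable whether a *given hyperplane* has only clean lifts in some finite cover.

**Petri nets.** Chalopin and Chepoi [CC] disproved Thiagarajan's conjecture that every regular event structure is the unfolding of a finite 1-safe Petri net. They conjectured that this property is undecidable for strongly regular event structures.

### New results

A *domino system* $W=(\Sigma,R_h,R_v,\sigma_0)$ consists of a finite set $\Sigma$, two binary relations on it, and a letter $\sigma_0\in\Sigma$. A *solution* is a map $s:\mathbb N^2\to\Sigma$ such that, for all $i,j\ge0$,
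$$s(0,0)=\sigma_0,\qquad (s(i,j),s(i+1,j))\in R_h,\qquad (s(i,j),s(i,j+1))\in R_v .$$
Existence of a solution is the origin-constrained domino problem, which is undecidable [Wa].

**Theorem 1.** From a domino system $W$ one can compute a finite nonpositively curved square complex $X_W$ with the following properties.

1. $\pi_1X_W$ contains no subgroup $\mathbb Z^2$.
2. If $W$ has no solution, then $\pi_1X_W$ is hyperbolic and $X_W$ is virtually special.
3. If $W$ has a solution, then $\pi_1X_W$ is not hyperbolic and $X_W$ is not virtually special.

Two corollaries are immediate. For the first, take any solvable $W$.

**Corollary 2.** Some finite nonpositively curved square complex has a non-hyperbolic fundamental group that contains no $\mathbb Z^2$.

**Corollary 3.** Virtual specialness, and hyperbolicity of the fundamental group, are both undecidable for finite nonpositively curved square complexes.

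Dimension two is the least possible in both statements. We also prove the conjecture of Chalopin and Chepoi.

**Theorem 4.** It is undecidable whether a strongly regular event structure, given by a finite directed nonpositively curved square complex and a base vertex, is isomorphic to the unfolding of a finite 1-safe Petri net.

### Method

Our construction has a parallel in the study of Petri net unfoldings by Lechenne and Paquet [LP], which builds on Kock's whole-grain nets [Ko]. Tokens with individual names behave rigidly. Forgetting the names creates symmetries, but each execution of the anonymous system can still be given names, though not uniquely.

We spread infinitely many named tokens over the plane and punch holes in their supports, so that boundedly many are present at each point (§2). Forgetting the names leaves finitely many tiles, which form $X_W$ (§§3–4). We then restore the names on every roughly square portion of an arbitrary flat (§5). This shows that a flat can switch to mirror-image tiles only along the side of a hole. The holes are shaped so that these sides cannot confine a flat (§6).

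The hierarchy is in the tradition of [Ro, GS, DRS]. The pattern of the holes is dual to Dranishnikov's flag-no-square subdivision of a square [Dr].

### Results used

Let $X$ be a finite connected square complex, with universal cover $\widetilde X$.

* If all vertex links are simple bipartite graphs, then $X$ is nonpositively curved. In that case a local isometry $\mathbb R^2\to X$ lifts to an isometric embedding in $\widetilde X$ [BH, II.5 and II.4.14].
* If $X$ is nonpositively curved, then $\pi_1X$ is hyperbolic if and only if $\widetilde X$ contains no isometrically embedded plane [BH, III.H.1.5]. Every subgroup $\mathbb Z^2$ acts cocompactly by translations on such a plane [BH, II.7.1].
* If $X$ is nonpositively curved and $\pi_1X$ is hyperbolic, then $X$ is virtually special [Ag].

The results needed for Theorem 4 are stated in §7.

## 2. Tokens and holes

Distances in $\mathbb R^2$ are measured in the sup norm. Rectangles are closed and parallel to the axes. To *enlarge* a rectangle by $\varepsilon$ is to take its closed $\varepsilon$-neighbourhood. A *cell* is a closed edge or square of the unit grid. Put
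$$N=32,\qquad u_j=N^j .$$

### Seams and plates

For $k\ge1$, a *$k$-seam*, or seam of level $k$, is a horizontal or vertical line whose coordinate lies in $u_k(\mathbb Z+\frac12)$. Parallel seams of levels $j<k$ are at least $u_j/2$ apart. The $k$-seams cut the plane into *$k$-blocks* $u_k(v+[-\frac12,\frac12]^2)$, indexed by $v\in\mathbb Z^2$. Define
$$\beta_k(z)=\lfloor z/u_k+(\tfrac12,\tfrac12)\rfloor,\qquad d_k(z)=\beta_k(z)-N\beta_{k+1}(z)\in[-16,16]^2 .$$
The function $d_k$ is $u_{k+1}\mathbb Z^2$-periodic. On a cell, these functions are evaluated at the midpoint.

The *bricks* are the translates under $4\mathbb Z^2$ of
$$[-1,1]\times[-2,2],\quad [1,3]\times[-1,1],\quad [1,2]\times[1,3],\quad [2,3]\times[1,3].$$
They tile the plane, and no side of a brick lies on a line whose coordinate is in $4\mathbb Z$. They cut $[0,4]^2$ into eight dominoes:

```
A B B C
A D E C
F D E G
F H H G
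```

A *plate of level $j\ge1$* is a brick scaled by $u_j/4$ and then enlarged by $u_{j-1}$. The plates of level $j$ cover the plane, have integer corners, and have diameter less than $2u_j$. They fall into $4N^2$ *classes* modulo $u_{j+1}\mathbb Z^2$. Distinct plates in one class are more than $u_j$ apart. Order the classes, in the same way at every level.

The *valuation* of a grid line is the largest $\nu\le\infty$ such that $N^\nu$ divides its coordinate. The $i$-seams and the sides of plates of level $i$ have valuation $i-1$. Since $6u_j<u_{j+1}$:

**(V)** A ball $U$ of radius $3u_j$ meets at most one vertical and at most one horizontal line of valuation greater than $j$.

So the plates of level at least $j$ whose boundary meets $U$ belong to at most four levels. Their number is therefore bounded by an absolute constant $C_0$. Put $C=C_0+34$.

### Construction of the holes

A *token* is a pair $(k,l)$ of integers with $k\ge l\ge1$. We call $l$ its *birth level*. Tokens are ordered lexicographically. There are two kinds: the *control tokens* $[k]=(k,k)$, and the *data tokens*, for which $k>l$.

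Each token receives a family of rectangles called *holes*, and each hole has a level. We treat the control tokens in increasing order, and then the data tokens in increasing order.

A control token starts with no holes. A data token $(k,l)$ starts with its *inherited holes*. These are the holes of $[k]$ of level $j>l$, enlarged by $u_l$ and still regarded as having level $j$.

For a token $a$ of birth level $l$, now run through the levels $j=l-5,l-6,\dots,1$. At each level, run through the classes in order. A plate $B$ of the current class and level $j$ becomes a hole of $a$ of level $j$, and we say that $a$ *takes* $B$, if both of the following hold.

* **(far)** $B$ is more than $u_j$ away from every hole that $a$ has so far, and from every $i$-seam with $|i-l|\le4$.
* **(quota)** Fewer than $q$ earlier tokens of the same kind have taken $B$. Here $q=1$ for control tokens and $q=C$ for data tokens.

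**Lemma 2.1.**

1. The holes of any one token are pairwise disjoint.
2. The holes of $[k]$ have level at most $k-5$ and miss all $i$-seams with $|i-k|\le4$.
3. If $k>l$, a crossing point of a $k$-seam and an $l$-seam lies in no hole of $(k,l)$, $(k+1,l)$ or $(k+1,l+1)$.

*Proof.* Two holes of a control token are more than $u_j$ apart, where $j$ is the lower of their levels. If a data token inherits both, it enlarges them by at most $u_{j-1}$, so they stay disjoint. The rest of (1), and (2), follow directly from the construction.

For (3), the plates taken by the three tokens miss the $l$-seam. A hole of level $j$ of $[k]$ or $[k+1]$ is more than $u_j$ from the $k$-seam, so the inherited holes miss that seam. ∎

**Lemma 2.2.** For every point $z$, at most $C+C^2$ tokens have no hole containing $z$.

*Proof.* Fix $K$ and consider only tokens $(k,l)$ with $k\le K$. Call such a token *$j$-alive* if $l\ge j$ and none of its holes of level at least $j$ contains $z$. Let $n_j$ and $m_j$ count the $j$-alive control and data tokens. Then $n_{K+1}=m_{K+1}=0$. It suffices to prove $n_j\le C$ and $m_j\le C^2$ by downward induction on $j$.

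Choose a plate $B\ni z$ of level $j$, and let $U$ be the ball of radius $3u_j$ about $z$. A token that takes $B$ is $(j+1)$-alive but not $j$-alive.

Suppose that fewer than $q$ of our tokens of a given kind take $B$. Then (quota) held for all of them. So each $j$-alive token $a=(k,l)$ of that kind falls under one of the following cases.

* $l\le j+4$. This allows 5 values of $l$.
* $l\ge j+5$, and $U$ meets an $i$-seam with $|i-l|\le4$. Then $i\ge j+1$. By (V) there are at most three such $i$, so at most 27 values of $l$.
* $l\ge j+5$, and $U$ meets an inherited hole of $a$. The hole does not contain $z$, so $U$ meets its boundary. Its sides have coordinates $8nu_{i-1}\pm(u_{i-1}+u_l)$ with $n\in\mathbb Z$ and $i>l$, and these have valuation $l$. By (V) this allows at most 2 values of $l$.
* $U$ meets a plate of level at least $j$ taken by $a$. Again $U$ meets its boundary. This allows at most $C_0q$ tokens.

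Thus, apart from at most $C_0q$ tokens, the $j$-alive tokens of that kind have at most 34 birth levels.

Consider control tokens. If one takes $B$, then $n_j\le n_{j+1}$, because only $[j]$ is born at level $j$. Otherwise $n_j\le34+C_0$. Hence $n_j\le C$ for all $j$.

If a data token $(k,l)$ is $j$-alive, then $[k]$ is $(l+1)$-alive. So each birth level has at most $C$ data tokens that are $j$-alive. If $C$ data tokens take $B$, then $m_j\le m_{j+1}+C-C$. Otherwise $m_j\le34C+C_0C=C^2$. ∎

### Holes cannot enclose a rectangle

Let $Q$ be a rectangle with nonempty interior. A side of $Q$ is *walled* if it is contained in a side of a hole, of any token, whose interior is disjoint from $Q$.

**Lemma 2.3.**

1. If two opposite sides of $Q$ are walled, their length is at most 9 times the distance between them.
2. The four sides of $Q$ are not all walled.

*Proof.* Let $j$ be the least level of the two, respectively four, holes involved. Use $u_j/4$ as the unit of length. A hole of level $j$ is then a brick enlarged by some $\varepsilon\in(0,\frac14]$. The sides of holes of higher level have coordinates within $\frac18$ of $4\mathbb Z$.

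(1) The coordinates of the two sides round to different integers. If both holes have level $j$, this is because enlargement moved the sides towards each other. Otherwise exactly one coordinate rounds to a multiple of 4. So the sides are at least $\frac12$ apart, which is $u_j/8$ in the original units. Their length is at most $4+\frac12$.

(2) Round the coordinates of $Q$ to the nearest integers. Opposite sides stay distinct. If one of the pair comes from level $j$, this was shown in (1). Otherwise the proof of (1) shows that they are at least 16 units apart.

Rounding is monotone. So each side of the rounded rectangle either lies on a line with coordinate in $4\mathbb Z$, or lies in a side of a brick outside the rectangle. At least one side is of the second sort. Intersect the rectangle with a square $4v+[0,4]^2$ whose interior meets that side, and translate. We obtain
$$[x_0,x_1]\times[y_0,y_1]\subsetneq[0,4]^2,$$
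each side of which lies in the boundary of $[0,4]^2$ or in a side of a single domino outside it.

The diagram gives the following conditions on the left and bottom sides. Those on the right and top sides follow from the symmetries $x\mapsto4-x$ and $y\mapsto4-y$.

| side | requirement |
|---|---|
| $x_0=1$ | $[y_0,y_1]\subset[0,2]$ or $[2,4]$ |
| $x_0=2$ | $[y_0,y_1]\subset[1,3]$ |
| $x_0=3$ | $[y_0,y_1]\subset[0,1]$, $[1,3]$ or $[3,4]$ |
| $y_0=1$ | $[x_0,x_1]\subset[1,3]$ |
| $y_0=2$ | $[x_0,x_1]=[0,1]$ or $[3,4]$ |
| $y_0=3$ | $[x_0,x_1]=[1,2]$ or $[2,3]$ |

If $[y_0,y_1]=[0,4]$, then $[x_0,x_1]=[0,4]$, which is excluded.

If $2\in\{y_0,y_1\}$, then by symmetry $[x_0,x_1]=[0,1]$. This forces $[y_0,y_1]=[0,2]$ or $[2,4]$, and the condition on the right side fails.

Otherwise one of $y_0,y_1$ is odd, so $[x_0,x_1]\subset[1,3]$. If $[y_0,y_1]$ is $[0,1]$ or $[3,4]$, then one vertical side lies on $x=2$, and its condition fails. In the remaining cases $y_0<2<y_1$. This excludes both $x_0=1$ and $x_1=3$, although one of them must hold. ∎

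## 3. Forgetting the names

Let $Z$ be a rectangle with integer corners, or an edge. A token is *present* at $Z$ if none of its holes contains $Z$. Let $L(Z)$ be the increasing list of these tokens. By Lemma 2.1(1), a token is absent exactly when its holes cover $Z$.

The *picture* $P(Z)$ consists of the following data, taken up to simultaneous translation by $N\mathbb Z^2$:

* the set $Z$, the seams that meet it (as lines), and the length of $L(Z)$;
* for each place in the list, the part of $Z$ covered by the holes of that token;
* for each place occupied by a control token $[k]$, the function $d_k|_Z$;
* all pairwise differences, truncated to $[-5,5]$, among the number $0$, the two coordinates of each listed token, and the level of each of these seams.

Tokens are referred to only by their places in the list. Their coordinates, and the levels of seams, are not otherwise recorded. Differences of absolute value at most 4 are recorded exactly.

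The picture of $Z$ determines the picture of every cell in $Z$. By Lemma 2.2, rectangles of a fixed size have only finitely many pictures.

Put $r=N^3$. The *type* of $v\in\mathbb Z^2$ is $\tau(v)=P(v+[-r,r]^2)$.

**Lemma 3.1.** There is a function $\delta$ such that $\tau(Nv+d)=\delta(\tau(v),d)$ for all $v,d\in\mathbb Z^2$ with $|d|\le N$.

*Proof.* Let the *upper structure* consist of the tokens of birth level at least 2, their holes of level at least 2, the seams of level at least 2, and the functions $d_k$ with $k\ge2$. At levels $j\ge2$, the construction refers only to the upper structure. Hence scaling by $N$, together with $(k,l)\mapsto(k+1,l+1)$, carries the whole structure onto the upper structure.

So $\tau(v)$ describes the upper structure on $Z=Nv+[-Nr,Nr]^2$. The upper tokens it does not list are absent throughout $Z$. It also determines $Nv$ modulo $N^2$. We recover the remaining data near $Nv$.

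* The 1-seams, the function $d_1$, and the plates of level 1 with their classes are determined by $Nv$ modulo $N^2$. The token $[1]$ has no holes.
* For $k\ge2$, the holes of $(k,1)$ are the upper holes of $[k]$ enlarged by $N$. If $[k]$ is not listed, then $(k,1)$ is absent throughout $Z$.
* Which tokens take a plate $B$ of level 1 depends on three things: the upper structure within distance $N$ of $B$, the order and truncated differences of the tokens present there, and the decisions at plates of earlier classes within distance $N$ of $B$. By induction on the class, it is determined by the upper structure within distance $4N^2\cdot3N=12N^3$ of $B$.

Since $Nr>N+r+2N+12N^3$, this determines all holes on $Nv+d+[-r,r]^2$. The new truncated differences, and hence the order of the list, are determined by the old ones. ∎

For a cell $c$, put $T_k(c)=\tau(\beta_k(c))$. Then
$$T_k(c)=\delta(T_{k+1}(c),d_k(c)).\tag{1}$$
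Every vertex of $c$ has the form $N\beta_1(c)+d$ with $|d|\le N$. Iterating (1), and applying Lemma 3.1 once more, gives the following.

**Lemma 3.2.** For each $k$, the type $T_k(c)$ and the position of $c$ modulo $u_k\mathbb Z^2$ determine the types of the vertices of $c$. Hence they determine $P(c)$ and, if $c$ is an edge, the pictures of both adjacent squares. ∎

## 4. The complex

Fix $W$. A *marking* of a cell $c$ assigns a value to each token in $L(c)$. A control token $[k]$ must receive $T_k(c)$. The data tokens receive letters of $\Sigma$, subject to the following conditions whenever the tokens concerned are present.

**(R0)** The token $(2,1)$ has value $\sigma_0$. For $k>l$, the values of $(k,l)$ and $(k+1,l)$ form a pair in $R_h$, and the values of $(k,l)$ and $(k+1,l+1)$ form a pair in $R_v$.

The *record* of a marked cell is its picture together with its list of values. There are finitely many records.

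If $e$ is a side of a square $c$, then $L(e)$ is a sublist of $L(c)$, and $P(c)$ specifies which sublist. A marking of $c$ induces a marking of $e$ with the same letters. Two further rules hold.

**(R1)** If $[k]$ and $[k+1]$ are present at a cell $c$, with values $\theta$ and $\theta'$, then $\theta=\delta(\theta',d_k(c))$.

**(R2)** A token present at a side $e$ of $c$ has the same value at $e$ and at $c$, unless it is a control token $[k]$ and $e$ lies on a $k$-seam.

In the exceptional case of (R2), the token $[k+1]$ is present at $e$ by Lemma 2.1(2), and it has the same value at $e$ and $c$. By (R1), that value determines the value of $[k]$ at both cells.

All three rules can be read from the picture, without knowing the names of the tokens. Therefore the record of a square determines the records of its four sides. Conversely, $[1]$ is always present, so Lemma 3.2 gives:

**(R3)** The record of a specified side $e$ of a square $c$ determines $P(c)$ and the values at $c$ of all tokens in $L(e)$.

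Define $X=X_W$ as follows. It has one vertex. It has one edge for each record of a marked edge, directed rightwards or upwards. It has one square for each record of a marked square, attached along the records of its sides.

The finite set of possible pairs (picture, control values) does not depend on $W$. So $X_W$ is computable from $W$.

**Lemma 4.1.** $X$ is nonpositively curved.

*Proof.* The link is bipartite, its two parts being the ends of horizontal edges and the ends of vertical edges. To see that it is simple, we show that the records of two specified adjacent sides $e,e'$ determine the record of the square $c$.

Suppose a token is absent at both $e$ and $e'$. The holes containing these edges meet, so they coincide. This hole is a rectangle, so it contains $c$. Thus $L(c)=L(e)\cup L(e')$, and (R3) applies. ∎

## 5. Restoring the names

Let $\Pi$ be another copy of the plane with its unit grid. A *flat* is a locally injective combinatorial map $F:\Pi\to X$ that sends horizontal edges to horizontal edges.

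A flat is a local isometry, because a 4-cycle in a simple bipartite graph is isometrically embedded. Conversely, an isometrically embedded plane in $\widetilde X$ contains every square whose interior it meets, by invariance of domain. It is therefore a union of squares forming a standard grid, and it gives a flat.

Fix a flat $F$. Within one column of $\Pi$, all horizontal edges inherit the same direction from $X$. Choose a continuous function $x:\mathbb R\to\mathbb R$ that is integral at integers and has slope $+1$ or $-1$ on each column, according to that direction. Define $y$ from the rows in the same way, and put
$$\pi=x\times y:\Pi\to\mathbb R^2 .$$
Each $F(c)$ is a record. If $e$ is a side of $c$ and $\pi e$ is the left side of $\pi c$, then $F(e)$ is the left side of $F(c)$. The same holds for the other three sides.

A *fold* is a grid line of $\Pi$ at which the slope changes. Squares $c,c'$ adjacent across a fold satisfy $\pi c=\pi c'$. By local injectivity, $F(c)\ne F(c')$.

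A *window* $D$ is a bounded rectangle in $\Pi$ with integer corners and nonempty interior. Its *extents* are the side lengths of the rectangle $\pi D$. A *chart* on $D$ is a vector $t\in\mathbb Z^2$ such that $F(c)$ has picture $P(\pi c+t)$ for every square $c$ of $D$. The same then holds for the edges of $D$.

A chart names the entries of $F(c)$ by the tokens in $L(\pi c+t)$. Since the rules depend only on pictures, **(R0)–(R3) hold with these names**. We do not assume that $[k]$ has the value $T_k(\pi c+t)$.

**Lemma 5.1.** Let $t$ be a chart on $D$ and let $a$ be a token. Suppose that, on each coordinate axis, no projection of a hole of $a$ contains the projection of $\pi D+t$. If $a=[k]$, suppose also that $\pi+t$ maps the interior of $D$ into the interior of a $k$-block. Then $a$ has the same value at all squares of $D$ where it is present.

*Proof.* By (R2), the value is preserved across every interior edge where $a$ is present. The components in $D$ of the preimages of its holes are pairwise disjoint rectangles, possibly degenerate. By hypothesis, none of them joins two opposite sides of $D$.

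For such a component $K$, the squares of $D$ that meet $K$ without lying in it form a cycle or an arc around $K$. These squares, and the edges between consecutive ones, meet $K$ without lying in it. So $a$ is present at all of them. Any path of adjacent squares that runs through $K$ can therefore be diverted around $K$. Hence any two squares where $a$ is present are joined by a path along which its value is constant. ∎

**Lemma 5.2.** Suppose that a cell $c\subset\mathbb R^2$ meets a $k$-seam, that $s\in u_k\mathbb Z^2$, and that $P(c)=P(c+s)$. Then $[k]$ and $[k+1]$ occupy the same places in $L(c)$ as in $L(c+s)$, and $s\in u_{k+1}\mathbb Z^2$.

*Proof.* The translated seam is also a $k$-seam. Both tokens are present by Lemma 2.1(2), and the picture identifies them by their differences from the level of the seam. Hence $d_k(c)=d_k(c+s)$. Since $\beta_k(c+s)=\beta_k(c)+s/u_k$, we get $s/u_k\in N\mathbb Z^2$. ∎

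**Proposition 5.3.** A window $D$ whose extents $w\le h$ satisfy $h\le10w$ has a chart.

*Proof.* Given a class $t_*\in\mathbb Z^2/u_k\mathbb Z^2$, the lines that $\pi+t_*$ maps into $k$-seams cut $D$ into windows, which we call *$k$-pieces*. A *$k$-atlas* consists of such a class and, on each $k$-piece, a chart $t\equiv t_*$ with the following property: at every square $c$ where $[k]$ is present, its value is $T_k(\pi c+t)$.

*A 1-atlas exists.* Pictures record positions modulo $N$, compatibly across edges, and this gives $t_*$. The first entry of every record is the value of $[1]$. By (R2) it is constant on each 1-piece, say equal to $\tau(v)$. Choose $t\equiv t_*$ that places the piece in the 1-block of index $v$. By Lemma 3.2, $t$ is a chart on the piece.

*If $w\ge N^{k-3}$, a $k$-atlas yields a $(k+1)$-atlas whose class refines the old one.* Apply Lemma 5.2 to the common edges of adjacent $k$-pieces. It shows that all charts of the atlas are congruent modulo $u_{k+1}$. This defines the new class $t_*$ and the $(k+1)$-pieces.

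Call the intersection of a $k$-piece with a $(k+1)$-piece a *room* if it has nonempty interior. We claim that for each room $R$, and all charts $t$ on $R$ with $t\equiv t_*\pmod{u_{k+1}}$:

* (a) Lemma 5.1 applies to $[k+1]$ on $R$.
* (b) There is a square $c_R$ of $R$, independent of $t$, at which $[k]$ and $[k+1]$ are present. The entries of $F(c_R)$ that they name are also independent of $t$.

If $k\le3$, these tokens have no holes and are identified by their differences from 0, so the claim holds.

Let $k\ge4$. Then $\pi R+t$ meets a vertical seam of level $k-3$, $k$ or $k+1$. Indeed, either a vertical side of $R$ is one of the cuts, or $R$ has the same horizontal extent as $D$, which is at least $u_{k-3}$. In the same way, $\pi R+t$ meets a horizontal seam of one of these levels. The holes of $[k]$ and $[k+1]$ miss these two entire lines, which proves (a).

For (b), take a square whose image meets one of the two seams. Seams of these levels are invariant under $u_{k+1}\mathbb Z^2$, so the choice is independent of $t$. The picture identifies both tokens by their differences from the level of the seam. This proves the claim.

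By (a), in the old atlas $[k+1]$ has a single value on each room. Adjacent rooms in one $(k+1)$-piece share an edge that maps into a $k$-seam. By Lemma 5.2 and (R2), their values agree. So $[k+1]$ has a single value $\tau(v)$ on each $(k+1)$-piece $S$.

Choose $t'\equiv t_*\pmod{u_{k+1}}$ that places $S$ in the $(k+1)$-block of index $v$. Let $R\subset S$ be a room with old chart $t$. Then
$$T_k(\pi c_R+t')=\delta\big(\tau(v),d_k(\pi c_R+t')\big)=\delta\big(\tau(v),d_k(\pi c_R+t)\big)=T_k(\pi c_R+t).$$
The first equality is (1), and the second is the periodicity of $d_k$. The third is (R1) at $F(c_R)$, together with the defining property of the $k$-atlas.

Both $T_k(\pi c+t')$ and $T_k(\pi c+t)$ are constant over the squares $c$ of $R$. So Lemma 3.2 shows that $t'$ is a chart on $R$. By (a) and (b) applied to $t'$, the token $[k+1]$ has value $\tau(v)$ wherever it is present in this chart. This holds for every room of $S$, so the vectors $t'$ form a $(k+1)$-atlas.

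*Conclusion.* Let $N^m\le w<N^{m+1}$. We obtain $k$-atlases with compatible classes for all $k\le m+4$. Both extents of $D$ are less than $10N^{m+1}<u_{m+2}/2$. So the image of $D$ meets vertical seams of at most one of the levels $m+2,m+3,m+4$, and horizontal seams of at most one of them. For a remaining level, $D$ is a single piece. ∎

## 6. The flats of $X$

**Lemma 6.1.** Let $t$ be a chart on $D$, and let $\ell$ be a fold through the interior of $D$. Then $\pi(\ell\cap D)+t$ lies in a side of a single hole. That hole is on the opposite side from the images of the squares adjacent to $\ell$.

*Proof.* Let $c,c'$ be squares of $D$ that share an edge $e\subset\ell$. Their records are different but have the same picture. By (R3), some token $a$ has different values at $c$ and $c'$ and is absent at $e$. So a hole $H$ of $a$ contains $\pi e+t$ but not $\pi c+t$.

Let $e_1$ be an edge of $\ell\cap D$ next to $e$. Let $c_1,c_1'$ be its adjacent squares, with $c_1$ next to $c$. The edges $c\cap c_1$ and $c'\cap c_1'$ have the same image, which meets $H$ without lying in $H$. By Lemma 2.1(1), $a$ is present at both.

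The exception in (R2) cannot occur for $a$ at an edge whose image meets $H$, by Lemma 2.1(2). So $a$ is present at $c_1$ and $c_1'$, with different values. By (R2) again, it is absent at $e_1$. The hole of $a$ containing $\pi e_1+t$ meets $H$, so it equals $H$. Continue along $\ell$ in both directions. ∎

**Proposition 6.2.** For every flat, both functions $x$ and $y$ are unbounded.

*Proof.* Suppose not. The argument is symmetric in the two coordinates, so assume that the range of $x$ has finite length $w$, and that the range of $y$ has length $h$ with $w\le h\le\infty$. Choose a bounded integer interval $I$ such that $x$ attains its minimum and its maximum in the interior of $I$. Both extrema occur at folds.

If $h\le10w$, choose an interval $J$ for $y$ in the same way. The window $D=I\times J$ has a chart $t$ by Proposition 5.3. By Lemma 6.1, all four sides of $\pi D+t$ are walled. This contradicts Lemma 2.3(2).

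If $h>10w$, choose $J$ so that $y(J)$ has length exactly $10w$. Again $D=I\times J$ has a chart $t$. The vertical sides of $\pi D+t$ are walled, have length $10w$, and are $w$ apart. This contradicts Lemma 2.3(1). ∎

Adding a row or column to a window increases an extent by at most 1. So every flat has windows with any prescribed positive integer extents.

**Proposition 6.3.** No flat is invariant under a translation $(p,0)$ with $p$ a positive integer.

*Proof.* Suppose $F$ is invariant under $(p,0)$. Then $x(\xi+p)-x(\xi)$ is a constant $\alpha$, and $\alpha\ne0$ because $x$ is unbounded. Choose $k$ with $u_k>|\alpha|$. Take a window $D$ with both extents equal to $u_k+p$, and a chart $t$ on it.

Remove the last $p$ columns of $D$. The remaining window $D'$ has horizontal extent at least $u_k$. Every square $c$ of $D'$ satisfies
$$P(\pi c+t)=P(\pi c+t+(\alpha,0)).$$
Pictures record positions modulo $N$, so $u_1$ divides $\alpha$. The rectangle $\pi D'+t$ meets seams of all levels $1,\dots,k-1$. Applying Lemma 5.2 to these in turn shows that $u_k$ divides $\alpha$, a contradiction. ∎

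**Proposition 6.4.** If $W$ has a solution, then $X_W$ has a flat that preserves the directions of edges. If $X_W$ has any flat, then $W$ has a solution.

*Proof.* The map $(i,j)\mapsto(i+j+2,j+1)$ is a bijection from $\mathbb N^2$ to the data tokens. It turns the conditions on a solution into (R0).

Given a solution, mark every cell of the plane with the corresponding letters, and send each cell to its record. This map preserves the directions of edges. The four edges at a vertex therefore go to four distinct vertices of the link, so the map is a flat.

Conversely, take a flat and an integer $n\ge2$. Choose a window with both extents equal to $u_n$, and a chart on it. The holes of the data tokens $(k,l)$ with $k\le n+1$ have level at most $n-4$, and hence diameter less than $u_n$. By Lemma 5.1, each of these tokens has a single value on the window.

For $l<k\le n$, the image of the window contains a crossing point of a $k$-seam and an $l$-seam. By Lemma 2.1(3), the tokens $(k,l)$, $(k+1,l)$ and $(k+1,l+1)$ are all present at a square whose image contains this point. Their values therefore satisfy (R0). Since $n$ is arbitrary, König's lemma gives a solution. ∎

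## 7. Proofs of the theorems

We use the following observation.

**(P)** In any finite colouring of $\mathbb N^2$, there are points $z$, $z+(p,0)$, $z+(0,p')$ of the same colour, with $p,p'>0$.

Indeed, suppose there are $\kappa$ colours. In an $n\times n$ box, at most $2\kappa n$ points are the last of their colour in their row or in their column. Take $n>2\kappa$.

### Proof of Theorem 1

The complex is computable and nonpositively curved by §4.

(1) A subgroup $\mathbb Z^2$ would act cocompactly on a plane in $\widetilde X$, by translations preserving its grid. The corresponding flat would be invariant under some $(p,0)$ with $p>0$. This contradicts Proposition 6.3.

(2) If $W$ has no solution, there is no flat by Proposition 6.4. So $\pi_1X$ is hyperbolic, and $X$ is virtually special by Agol's theorem.

(3) If $W$ has a solution, there is a direction-preserving flat $F$, so $\pi_1X$ is not hyperbolic.

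Suppose that $Y$ is a finite special cover of $X$, with the edge directions lifted from $X$. Hyperplanes of $Y$ neither self-intersect nor directly self-osculate. Hence distinct edges leaving a vertex are dual to distinct hyperplanes.

Lift $F$ to $Y$, and colour lattice points by their images. Consider the rectangle spanned by three points as in (P). Its left and right sides are directed paths that start at the same vertex of $Y$ and cross the same sequence of hyperplanes. They are therefore equal. The same holds for its bottom and top sides.

Repeating this rectangle gives a doubly periodic, direction-preserving map $\Pi\to X$. This map is a flat, which contradicts Proposition 6.3. ∎

### Proof of Theorem 4

A square complex is *directed* if its edges are oriented so that opposite sides of each square agree. The *future* of a vertex is the set of vertices reachable from it by directed paths, ordered by reachability. We use two published facts.

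* Let $X'$ be a finite directed nonpositively curved square complex. The future of any vertex of $\widetilde{X'}$ is the domain of a regular event structure, called *strongly regular*. If $\widetilde{X'}$ is hyperbolic, this event structure is the unfolding of a finite 1-safe Petri net [CC].
* The domain of the unfolding of a finite 1-safe Petri net has a *regular nice labelling* ([Th]; see [CC, §2]). This labels the edges by a finite alphabet so that edges leaving a vertex have distinct labels, opposite sides of a square have equal labels, and the labelled futures have finitely many isomorphism types.

Following [CC], we encode the edges of $X_W$ by pendant edges. Number the edges of $X_W$ as $1,2,\dots$, and subdivide each square into four, keeping directions. At the midpoint of edge number $i$, attach $i$ pendant edges directed outwards. The result $X'$ is finite, directed and nonpositively curved. Let $\mathcal E_W$ be the event structure given by the future of a lift $o$ of the original vertex.

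If $W$ has no solution, then $\widetilde{X'}$ is hyperbolic. So $\mathcal E_W$ is the unfolding of a finite 1-safe net.

Suppose that $W$ has a solution and that $\mathcal E_W$ has a regular nice labelling. The future of $o$ contains a subdivided quadrant of a direction-preserving flat. Colour the original lattice points of this quadrant by the types of their labelled futures, and take a rectangle as in (P).

The left and right sides of the rectangle carry the same sequence of labels. So an isomorphism from the labelled future of $z$ to that of $z+(p,0)$ maps the left side to the right side. It preserves, at each vertex, the number of out-neighbours that have no outgoing edge. At a midpoint, this number identifies the edge of $X_W$. Hence the two sides are the same path in $X_W$.

The same argument applies to the bottom and top sides. We again obtain a periodic flat, which contradicts Proposition 6.3.

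Thus $\mathcal E_W$ is the unfolding of a finite 1-safe Petri net if and only if $W$ has no solution. ∎
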